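\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{coro*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Or}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\rb}{\overline\rho}
\newcommand{\rr}{\overline r}
\newcommand{\wX}{\widetilde X}
\newcommand{\wm}{{\widetilde\m}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Art}{\operatorname{Art}}
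\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\der}{{\operatorname{der}}}
\numberwithin{equation}{section}

\begin{document}

\title{Base change for torsion classes of $\GL_n$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove solvable base change for Hecke eigenclasses in the mod $p$ cohomology of $\GL_n$ over CM fields, in any dimension. The classes need not lift to characteristic zero, and their weight, level, cohomological degree and local behaviour at $p$ are arbitrary. We assume that the Galois image is large and that the base field has enough places above $p$. The proof applies the Taylor--Wiles method to the unitary group $U(n,n)$ at an Eisenstein maximal ideal, and uses the Galois action on its Shimura variety to show that the boundary cohomology cannot vanish.
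\end{abstract}

\maketitle

\setcounter{section}{-1}

\section*{Introduction}

Our purpose is to extend solvable base change from automorphic representations to torsion cohomology classes. Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Scholze (\cite{sch}) attaches to every Hecke eigenclass in the mod $p$ cohomology of a congruence subgroup of $\GL_n(F)$ a semisimple representation
\[ \rb:\Gal(\overline F/F)\to\GL_n(\overline\F_p). \]
The representations obtained in this way are called {\em modular}. Functoriality predicts that the restriction of a modular representation to a finite extension $F'$ of $F$ is again modular.

Base change is the first step in the modularity lifting theorems for representations of unitary type, such as those of \cite{cht} and \cite{gue}: one passes to a solvable extension over which the local behaviour is simple. There $\rb$ comes from a cusp form, and the theorem of Arthur and Clozel (\cite{ac}) applies. Outside the unitary type setting, the method of Calegari and Geraghty (\cite{cg}) works with torsion classes, which in general are not expected to lift to characteristic zero and are invisible to the trace formula. For cyclic extensions of degree $p$, base change follows from Smith theory, as in the work of Treumann and Venkatesh (\cite{tv}). In other degrees, the only general results we know of concern the size of the torsion and not its Hecke eigenvalues (\cite{bl}). The lifting theorems of \cite{acc} and \cite{cn} assume that $\rb$ has an automorphic lift.

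Our argument runs as follows. The class of $\rb$ appears in the boundary of the Shimura variety of $U(n,n)$, and this produces cusp forms of unitary type with residual representation $\rb\oplus\rb^{c,\vee}(1-2n)$. These can be base changed to $F'$. The problem is to return to the boundary. Suppose that the boundary cohomology over $F'$ vanishes, and put $d'=[F'^+:\Q]$. The patched cohomology of the Shimura variety is then a Cohen--Macaulay module. Away from the reducible locus, its Galois action splits it into $nd'+1$ consecutive twists of a single sheaf by a line bundle $\mathcal L$. On the other hand, a computation with Selmer groups shows that near a suitable point $\mathcal L$ and $\mathcal L^{-1}$ are generated by $nd'$ sections in total. Two Koszul complexes show that these facts are incompatible.

Section 1 contains the algebra behind this contradiction and two lemmas on monodromy groups. In Section 2 we choose auxiliary places and bound the Selmer groups. In Section 3 we recall what is known about the cohomology of $U(n,n)$ and construct the cusp forms. Section 4 contains the patching argument, and in Section 5 we deduce the following results.

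\begin{thm*}
Let $n\geq2$, let $p>\max(2n,5)$ be a prime, and let $F$ be a CM field containing an imaginary quadratic field in which $p$ splits. Let $F'/F$ be a finite extension of CM fields, and let $E$ be the normal closure of $F'$ over $\Q$. Let
\[ \rb:\Gal(\overline F/F)\longrightarrow\GL_n(\overline\F_p) \]
be a modular representation. Suppose that the following conditions hold.
\begin{enumerate}[(i)]
\item There is a finite field $k_1$ such that $\rb$ takes values in $\overline\F_p^\times\GL_n(k_1)$ and $(\rb,\rb^c)(\Gal(\overline F/E))$ contains $\SL_n(k_1)\times\SL_n(k_1)$.
\item $\zeta_p\notin E$.
\item $n^2[F_v^+:\Q_p]<[F^+:\Q]$ for every place $v|p$ of $F^+$.
\item $F'/F$ is Galois and solvable.
\end{enumerate}
Then $\rb|_{\Gal(\overline F/F')}$ is modular.
\end{thm*}

\begin{coro*}
Let $L/\Q$ be an abelian extension of $p$-power degree greater than $n^2$, linearly disjoint from $F$, in which $p$ splits completely. The theorem remains true if (iii) and (iv) are replaced by the condition that $F'$ is a solvable Galois extension of $FL$.
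\end{coro*}

Some comments on the hypotheses are in order. Nothing is assumed about $\rb$ at any finite place. In particular there is no Fontaine--Laffaille or ordinarity condition, and $p$ may ramify. Condition (i) describes the generic case, in which $\rb$ is neither of unitary type nor a base change from $F^+$. Under (iv) it can be checked over the normal closure of $F$, since $\SL_n(k_1)$ is perfect. Condition (ii) is used to choose Taylor--Wiles places. Condition (iii) is of the kind that appears in the degree shifting of \cite{acc}; it holds, for instance, if $p$ splits completely and $[F^+:\Q]>n^2$. The corollary has no such condition and applies to imaginary quadratic $F$. Condition (iv) is used only to base change conjugate self dual cusp forms on $\GL_{2n}$, so the theorem extends to every extension along which that becomes known (Theorem \ref{main}). We do not prove descent from $F'$ to $F$, and we do not control the level of the class obtained.

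The construction of cusp forms from the boundary follows \cite{acc} and \cite{cn}; see \cite{hev} and \cite{ahtw} for its later development. The relation between reducibility and Selmer groups is taken from \cite{bc}, and the use of the congruence relation from \cite{nek}. Lemma \ref{window} is suggested by the fact that only a bounded range of modules of covariants for a torus is Cohen--Macaulay (\cite{vdb}).

\section{Notation and conventions}

\subsection{Galois representations}
We write $\Gamma_F$ for an absolute Galois group, $\Gamma_w$ for a decomposition group, and $\Gamma^\der$ for the closure of the commutator subgroup of a profinite group $\Gamma$. We use the normalizations of \cite{acc}. Thus $\Art$ takes uniformizers to geometric Frobenius elements, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. Fix $\overline\Q_p\cong\mathbb C$. We let $\Or$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$.

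By a {\em cusp form of unitary type} we mean a conjugate self dual, cohomological, cuspidal automorphic representation $\Pi$ of $\GL_{2n}$ over a CM field. Its Galois representation $r(\Pi)$ satisfies $r(\Pi)^c\cong r(\Pi)^\vee(1-2n)$, is de Rham and pure of weight $2n-1$, and satisfies local-global compatibility at all finite places (\cite{car1,car2}).

\subsection{Modular representations}
For a neat compact open subgroup $U\subset\GL_n(\A_F^\infty)$, let
\[ X_U=\GL_n(F)\backslash\GL_n(\A_F)/UU_\infty\R_{>0}, \]
where $U_\infty$ is a maximal compact subgroup. We say that $\rb$ is {\em modular} if for some $U$ there is an eigenclass in $H^*(X_U,\overline\F_p)$ whose eigenvalues $t_w^{(j)}$ for the usual Hecke operators $T_w^{(j)}$ satisfy
\[ \det(X-\rb(\Frob_w))=X^n+\sum_{j=1}^n(-1)^jq_w^{j(j-1)/2}t_w^{(j)}X^{n-j} \]
for almost all $w$. By the Hochschild--Serre spectral sequence, allowing coefficient systems gives the same notion, and $U$ may be taken to be any sufficiently small principal congruence subgroup. Modularity is preserved by twists, by passage to the conjugate dual, and by automorphisms of $\overline\F_p$.

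\subsection{Standing assumptions}\label{setup}
Until the end of Section 4 we keep the notation of the theorem and assume (i), (ii) and (iii). Let $F_0\subset F$ be the imaginary quadratic field. Put
\[ d=[F^+:\Q],\qquad e=[F':F],\qquad d'=ed,\qquad \mathbf S=\SL_n(k_1)\times\SL_n(k_1). \]
We may assume that $e\geq2$. Let $S_0$ be a finite set of rational primes containing $p$, the primes ramified in $F'$, and the primes dividing a level at which $\rb$ occurs. We also require that a fixed Whittaker datum for the quasi-split group $U(n,n)$ over $F'^+$ be unramified outside $S_0$.

There is a prime $q_0\notin S_0$, split completely in $E(\zeta_p)$, such that $\rb(\Frob_w)$ has distinct eigenvalues for all $w|q_0$. Indeed, the projective image of $\Gamma_E^\der$ under all the $\Gamma_\Q$-conjugates of $\rb$ is a subdirect product of copies of the simple group $\operatorname{PSL}_n(k_1)$. It is therefore a product of diagonals twisted by automorphisms, and automorphisms preserve the property of having distinct eigenvalues. Now apply the Chebotarev density theorem.

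Choose a prime $t>\max(2n,[E:\Q])$ not dividing $p(p-1)\#\rb(\Gamma_F)$. By the Grunwald--Wang theorem there is a character $\theta:\Gamma_\Q\to k^\times$ of order $t$ which is unramified and non-trivial at each prime of $S_0\cup\{q_0\}$. Let $S$ consist of $S_0$ and the primes where $\theta$ ramifies. {\em We replace $\rb$ by $\rb\otimes\theta$}, and put
\[ \rb'=\rb^{c,\vee}(1-2n),\qquad \rr=\rb\oplus\rb'. \]
The following properties hold.
\begin{enumerate}[(P1)]
\item For every $w|q_0$, no ratio of two eigenvalues of $\rr(\Frob_w)$ is $q_0$. Thus $\rr$ is decomposed generic over $F$ and over $F'$.
\item Every decomposition group of $E$ above $S$ contains an element $z$, acting trivially on $\mu_{p^\infty}$, with $\rr(z)=\diag(\zeta1_n,\zeta^{-1}1_n)$ and $\zeta$ of order $t$.
\item There is $g_0\in(\Gamma_E^\der)^\der$ such that $\rr(g_0)$ has $2n$ distinct eigenvalues.
\end{enumerate}
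For (P1), a ratio between the two blocks has order divisible by $t$. For (P2), take the pro-$t$ part of an element on which $\theta$ is non-trivial. For (P3), use that $\mathbf S$ is perfect, and take a regular split element of $\SL_n(\F_p)$ in one block and an irreducible element in the other.

\section{Some lemmas in algebra}

\begin{lemma}\label{window}
Let $(A,\m)$ be a noetherian local ring and $Y=\Spec A-\{\m\}$. Let $\mathcal L$ be an invertible sheaf on $Y$ generated by sections $b_1,\dots,b_r$, and suppose that $\mathcal L^{-1}$ is generated by $c_1,\dots,c_s$, where $r,s\geq1$ and each $b_ic_j$ is the restriction of an element of $\m$. Let $\mathcal N$ be a coherent sheaf on $Y$. Suppose that for $0\leq j<r+s$ the module $N_j=H^0(Y,\mathcal N\otimes\mathcal L^j)$ is finitely generated and satisfies $H^i_\m(N_j)=0$ for $i\leq\max(r,s)$. Then $\mathcal N=0$.
\end{lemma}

\begin{proof}
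The Koszul complex of the $b_i$ gives a complex
\[ K^\bullet:\quad N_0\to N_1^{\oplus r}\to\dots\to N_{r-1}^{\oplus r}\to N_r \]
in degrees $0,\dots,r$, which is exact on $Y$. Hence $H^i(K^\bullet)=H^i_\m(K^\bullet)$. By hypothesis the right hand side vanishes for $i\leq r$. In particular $N_r=\sum b_iN_{r-1}$. The Koszul complex of the $c_j$ involves $N_{r+s-1},\dots,N_{r-1}$, and gives in the same way $N_{r-1}=\sum c_jN_r$. Thus $N_r=\m N_r$, so $N_r=0$. As $Y$ is quasi-affine, $\mathcal N=0$.
\end{proof}

Let $\mathbf N\subset\GL_n(k)^2$ be the group generated by $\rr(z)$ and the monomial matrices in $\SL_n(\F_p)^2$. Its order is prime to $p$.

\begin{lemma}\label{mono}
Let $A$ be a complete noetherian local $\Or$-algebra with residue field $k$ which is a domain, and let $\Omega$ be an algebraic closure of its fraction field. Let $\Gamma$ be a group and $\Gamma_1$ a normal subgroup. Let $\sigma:\Gamma\to\GL_{2n}(\Omega)$ be irreducible. Suppose that its characteristic polynomials have coefficients in $A$ and reduce to those of a homomorphism $\overline\sigma:\Gamma\to\GL_n(k)^2$ with $\overline\sigma(\Gamma_1)\supset\mathbf S$.
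\begin{enumerate}[(1)]
\item $\sigma|_{\Gamma_1}$ is irreducible.
\item Suppose that $\sigma(\Gamma_1)$ is infinite modulo scalars, and that there are $g_\nu\in\Gamma_1$, for $\nu\in\mathbf N$, such that $\overline\sigma(g_\nu)=\nu$ and $\nu\mapsto\sigma(g_\nu)$ is a homomorphism. Then the Zariski closure $G$ of $\sigma(\Gamma_1)$ contains $\SL_{2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The restriction is semisimple and its constituents are conjugate under $\Gamma$. Their traces lie in the integral closure of $A$ in $\Omega$, which is local, so they can be reduced. If the restriction were reducible, it would have two constituents, reducing to the two blocks of $\overline\sigma$. These cannot be conjugate, because the traces of the blocks are distinct on $\Gamma_1$ and invariant under conjugation by $\Gamma$.

(2) First, $G$ permutes the summands of no non-trivial decomposition of $\Omega^{2n}$. Otherwise the kernel $\Gamma_2$ of the permutation action would be normal of index prime to $p$ in $\Gamma_1$. As $\mathbf S$ is generated by elements of order $p$, we would have $\overline\sigma(\Gamma_2)\supset\mathbf S$, contradicting (1). It follows that $G^0$ is reductive and is not a torus, since a normal torus would be scalar. So $\mathfrak g=\operatorname{Lie}G$ contains a non-zero nilpotent element. It also follows that the unital associative algebra $\mathcal A$ generated by $\mathfrak g$, being normalized by $G$, has no radical and no non-trivial central idempotent.

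In a suitable basis $\mathbf N$ acts by the Teichm\"uller lifts of its monomial matrices. Since $p\geq7$, its diagonal subgroup acts on the root spaces of $\mathfrak{gl}_{2n}$ by distinct non-trivial characters. Moreover $\mathbf N$ permutes transitively the root spaces inside each of the four $n\times n$ blocks. Hence $\mathfrak g$ is the sum of a diagonal subalgebra and of all the root spaces of some non-empty set of blocks. If this set contained exactly one off-diagonal block, $\mathcal A$ would have a radical. If it contained none, $\mathcal A$ would have a non-trivial central idempotent. So it contains both, $\mathfrak g\supset\mathfrak{sl}_{2n}$, and $G\supset\SL_{2n}$ by dimension.
\end{proof}

The next lemma is a simple case of the results of \cite{nek}.

\begin{lemma}\label{congr}
Let $\Gamma$ be a profinite group, and let $\sigma_1,\dots,\sigma_m:\Gamma\to\GL_{2n}(\overline\Q_p)$ be continuous representations whose joint Zariski closure contains $\SL_{2n}^m$. Put $V=\bigotimes_i\bigwedge^n\sigma_i$, and let $\psi$ be a continuous character. Let $H$ be a continuous finite dimensional representation on which every $g\in\Gamma$ satisfies the characteristic polynomial of $(V\otimes\psi)(g)$. Then $H|_{\Gamma^\der}$ is a direct sum of copies of $V$.
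\end{lemma}

\begin{proof}
Let $G$ be the Zariski closure of the image of $\Gamma$ in $\GL_{2n}^m\times\GL_1\times\GL(H)$. The polynomial relation holds on $G$. So the kernel $J$ of the projection to $\GL_{2n}^m\times\GL_1$ is unipotent, and it is the unipotent radical of $G^0$. Let $G_1$ be a Levi factor of $G^0$. The weights of $G_1$ on $H$ are among those of $V\otimes\psi$, which have multiplicity one and form a single Weyl orbit. Hence $H|_{G_1}$ is a sum of copies of $V\otimes\psi$.

If $J\neq1$, the $G_1$-module $\operatorname{Lie}J\subset\End(H)$ has its weights in the root lattice, so it contains a vector $x\neq0$ of weight zero. For a general element $y$ of the maximal torus, $y\exp(x)$ is then not semisimple on $H$, although it satisfies a separable polynomial. Thus $J=1$, and the commutator subgroup of $G$ is $\SL_{2n}^m\subset G_1$.
\end{proof}

\section{Selmer groups and auxiliary places}

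A place of $F^+$ or $F'^+$ is {\em auxiliary of level $N\geq1$} if it lies above a prime outside $S\cup\{q_0\}$ which splits completely in $E(\zeta_{p^N})$, and if Frobenius at it has $2n$ distinct eigenvalues on $\rr$.

\subsection{Selmer groups in a family of twists}
Let $\Sigma$ be a set of $p$-adic places of $F^+$, and let $\Sigma'$ be its complement. Put
\begin{equation}\label{rs}
\begin{gathered}
r_0=n^2\sum_{v\in\Sigma}[F_v^+:\Q_p]-\frac{n(n-1)d}{2},\qquad s_0=nd-r_0,\\
r=e\max(0,r_0)+e\max(0,-s_0),\qquad s=e\max(0,s_0)+e\max(0,-r_0).
\end{gathered}
\end{equation}
Let $A_m=k[x]/(x^m)$. For a finite Galois module $M$ over $F^+$ or $F'$, let $\Sel_\Sigma(M)\subset H^1(M)$ consist of the classes which are trivial at the places above $\Sigma'$, and unramified at the finite places lying neither above $S$ nor above an auxiliary place of $F^+$. Define $\Sel_{\Sigma'}$ symmetrically.

\begin{prop}\label{selmer}
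For every $N\geq1$ there are a set $R_N$ of auxiliary places of $F^+$ of level $N$, of cardinality independent of $N$, and a character $\chi=\chi_N:\Gamma_{F^+}\to1+xA_{p^N}$ unramified outside $R_N$, such that for all $m\leq p^N$
\begin{align*}
\dim_k\Sel_\Sigma\bigl(\Hom(\rb',\rb)\otimes A_m(\chi^2)|_{\Gamma_{F'}}\bigr)&\leq rm+C_0,\\
\dim_k\Sel_{\Sigma'}\bigl(\Hom(\rb,\rb')\otimes A_m(\chi^{-2})|_{\Gamma_{F'}}\bigr)&\leq sm+C_0,
\end{align*}
with $C_0$ independent of $N$ and $m$.
\end{prop}

\begin{proof}
The module $\Hom(\rb',\rb)=\rb\otimes\rb^c(2n-1)$ has two extensions $W^\pm$ to $\Gamma_{F^+}$, which are twists of the Asai representation. We label them so that every complex conjugation has a fixed space of dimension $n(n\mp1)/2$. Let $\eta$ run over the composition factors of the permutation representation on $\Gamma_{F^+}/\Gamma_{F'^+}$. Their dimensions add up to $e$, and complex conjugations act trivially on them. After induction from $F'$ to $F^+$, the two modules in the statement have composition factors $W^\pm\otimes\eta$ and $(W^\pm)^\vee\otimes\eta$ respectively.

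Let $W$ be one of these, and let $\Sel$ mean $\Sel_\Sigma$ in the first case and $\Sel_{\Sigma'}$ in the second. Put $W^*=W^\vee(1)$. By (i), $W$ is absolutely irreducible. By (P2), $W\not\cong W^*$, and $W$ has no local $H^0$ or $H^2$ above $S$. At auxiliary places all the local cohomology of $W$ vanishes. Let $a$ and $a'$ be the dimensions of $\Sel(W)$ and of the dual Selmer group in $H^1(W^*)$. The Greenberg--Wiles formula gives
\[ \frac{a-a'}{\dim\eta}=r_0,\ -s_0,\ s_0,\ -r_0 \]
for $W^+\otimes\eta$, $W^-\otimes\eta$, $(W^+)^\vee\otimes\eta$, $(W^-)^\vee\otimes\eta$ respectively. We will choose $\chi$ so that, for every $W$,
\begin{equation}\label{claim}
\text{the image of }\Sel(W\otimes A_2(\chi^{\pm2}))\to\Sel(W)\text{ has dimension at most }\max(0,a-a').
\end{equation}
This suffices. Indeed, $\Sel$ is left exact on our modules, as they have no invariants locally at $p$. Induction on $m$ then gives $\dim\Sel(W\otimes A_m(\chi^{\pm2}))\leq a+m\max(0,a-a')$, and we conclude by Shapiro's lemma and by summing over composition factors.

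Choose cocycles $b_1,\dots,b_a$ and $c_1,\dots,c_{a'}$ giving bases of the two Selmer groups. The class of $b_i\cup c_j$ in $H^2(F^+,k(1))$ is everywhere locally trivial, so $b_i\cup c_j=d\xi_{ij}$ for a continuous cochain $\xi_{ij}$. Choose a finite set $S_1$ of places of $F^+$, containing those above $S$, such that the $S_1$-class group is trivial and all these cochains, for all $W$, factor through an extension unramified outside $S_1$. If $g\in\Gamma_{F^+(\zeta_p)}$ and $g-1$ is invertible on $W$, define an $a\times a'$ matrix $\mu_W(g)$ by
\[ \mu_W(g)_{ij}=\langle(g-1)^{-1}b_i(g),c_j(g)\rangle-\xi_{ij}(g). \]

{\em An obstruction.} Suppose that $\chi^{\pm2}\equiv1+x\phi\bmod x^2$, where $\phi:\Gamma_{F^+}\to k$ is locally trivial at $S_1$ and unramified outside a set $R$ of auxiliary places. Suppose that $b=\sum y_ib_i$ lifts to a cocycle $b+xb'$ defining a Selmer class. Then $db'=-\phi\cup b$. Fix $j$ and put $c=c_j$, $\xi=\sum y_i\xi_{ij}$. The cochain
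\[ \omega=b'\cup c-\phi\cup\xi \]
is a $2$-cocycle with values in $k(1)$. We compute its local invariants.

At a non-auxiliary place of $S_1$ we have $\phi=0$, and $b'$ is a cocycle satisfying the local condition, so the invariant is zero. At a non-auxiliary place outside $S_1$ the class is unramified. Let $v$ be auxiliary. Locally $b=d\beta$ with $\beta\in W$, and the cocycle $b'-\phi\cup\beta$ is a coboundary. So $\omega$ is cohomologous to $\phi\cup(\beta\cup c-\xi)$. This vanishes if $v\in S_1$. Otherwise the second factor is an unramified cocycle, with value $\sum_iy_i\mu_W(\Frob_v)_{ij}$ at $\Frob_v$. The invariant is this value multiplied by $\phi(\tau_v)$, for a suitable generator $\tau_v$ of tame inertia. The reciprocity law now gives
\begin{equation}\label{recip}
(y_1,\dots,y_a)\cdot\sum_{v\in R}\phi(\tau_v)\mu_W(\Frob_v)=0.
\end{equation}

{\em The choice of $\chi$.} Let $E_\infty$ be the extension of $E(\zeta_{p^\infty})$ cut out by $\rr$. The element $z$ is central in $\Gal(E_\infty/F^+)$ and acts on $W$ and $W^*$ by non-trivial scalars. So restriction to $E_\infty$ is injective on $H^1(W)$ and $H^1(W^*)$. Since $W$ and $W^*$ are absolutely irreducible and non-isomorphic, the image of the homomorphism
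\[ ((b_i),(c_j)):\Gamma_{E_\infty}\to W^a\oplus(W^*)^{a'} \]
spans the target over $k$. For $h,h'\in\Gamma_{E_\infty}$ we have
\[ \mu_W(g_0[h,h'])_{ij}-\mu_W(g_0)_{ij}=\pm\bigl(\langle b_i(h),c_j(h')\rangle-\langle b_i(h'),c_j(h)\rangle\bigr). \]
These differences span the space of all $a\times a'$ matrices. So there are finitely many elements $g_l$ of the form $g_0[h,h']$ such that the $\mu_W(g_l)$ span, for every $W$. After enlarging $k$, choose $\lambda_l\in k$ such that $\sum\lambda_l\mu_W(g_l)$ has rank $\min(a,a')$ for every $W$.

The $g_l$ act trivially on $E$, on $\mu_{p^\infty}$, and on all $p$-power roots of elements of $F^+$. By the Chebotarev density theorem there are distinct auxiliary places $v_l\notin S_1$ of level $N$, with $\mu_W(\Frob_{v_l})=\mu_W(g_l)$ for all $W$, at which every $S_1$-unit is a $p^N$-th power. By class field theory there is a surjection $\phi_l:\Gamma_{F^+}\to\Z/p^N\Z$ which is locally trivial at $S_1$ and unramified outside $v_l$, with $\phi_l(\tau_{v_l})=1$. Put $R_N=\{v_l\}$ and $\chi=\prod_l(1+\lambda_lx)^{\phi_l}$. Then (\ref{recip}) implies (\ref{claim}).
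\end{proof}

\subsection{Taylor--Wiles places}
We call a member of a set of places {\em isolated} if no other member has the same residue characteristic.

\begin{prop}\label{tw}
For every $N\geq1$ there is a set $Q_N$ of auxiliary places of $F'^+$ of level $N$, of cardinality $q$ independent of $N$, with the following properties.
\begin{enumerate}[(1)]
\item $Q_N$ contains all the places above $R_N$, and at least $(nd')^2+1$ isolated places.
\item A class in $H^1(F',\ad\rb(1))$ which is unramified outside $S$ and trivial above $Q_N$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
By (P3) there are auxiliary places above infinitely many primes. So it is enough to find, for each non-zero class $\kappa$, an auxiliary place of level $N$ above which it is non-trivial.

Let $E_N$ be the extension of $E(\zeta_{p^N})$ cut out by $\rr$. The group $\Gal(E_N/F')$ has $\mathbf S$ as a normal subgroup, and $\Gal(E_N/E)/\mathbf S$ is abelian. We have $H^i(\mathbf S,\ad^0\rb)=0$ for $i\leq1$ because $p\geq7$ and $p\nmid n$ (\cite[\S2.5]{cht}), and $H^1(\mathbf S,k)=0$. By (ii), the abelian group just mentioned acts non-trivially on $k(1)$. It follows that $H^1(\Gal(E_N/F'),\ad\rb(1))=0$.

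The span of $\kappa(\Gamma_{E_N})$ therefore contains the scalars or $\ad^0\rb$. So for some $h\in\Gamma_{E_N}$ we have $\kappa(hg_0)\notin(g_0-1)\ad\rb$. A place of degree one whose Frobenius is close to $hg_0$ has the required property.
\end{proof}

\section{Cohomology of unitary groups}

\subsection{The quasi-split group}
Let $L$ be $F$ or $F'$. Let $\widetilde G$ be the quasi-split unitary group in $2n$ variables attached to $L/L^+$, with Siegel parabolic $P=MN$ and $M=\operatorname{Res}_{L/L^+}\GL_n$, as in \cite[\S2.2]{acc}. For a neat level $K=\prod K_v$, let $\wX_K$ be its locally symmetric space, of complex dimension $D=n^2[L^+:\Q]$. Let $\partial\wX_K$ be the Borel--Serre boundary, and $\wX_K^P$ the stratum attached to $P$.

Fix a prime of $F_0$ above $p$. It selects a place $w$ of $L$ above each $v|p$, and we identify $\widetilde G(L_v^+)$ with $\GL_{2n}(L_w)$. We work in a single weight, for which the Hodge--Tate weights at each embedding of each such $L_w$ are
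\[ h_i=2^i,\qquad i=1,\dots,2n. \]
Let $\mathcal V$ be the corresponding dual Weyl module over $\Or$. The set of the $h_i$ cannot be divided into two parts with the same sum, or into two parts which are translates of each other. The second property says that the weight is CTG in the sense of \cite[\S4.3]{acc}.

At $v|p$ the level will be
\[ K_v(b)=\Bigl\{g\in\GL_{2n}(\Or_{L_w}):\ g\equiv\begin{pmatrix}1_n&*\\0&1_n\end{pmatrix}\bmod p^b\Bigr\},\qquad b\geq1. \]
The level will be hyperspecial outside $S$ and finitely many auxiliary places. We use the spherical Hecke operators away from the rational primes below these, and we let $\wm$ be the maximal ideal defined by $\rr|_{\Gamma_L}$. Let $\mathcal V'$ be the tensor product of $\mathcal V$ with a finite free $\Or$-module on which the level at the auxiliary places acts through a finite $p$-group.

\begin{thm}\label{known}
\begin{enumerate}[(1)]
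\item $H^i(\wX_K,\mathcal V'/\varpi)_\wm=0$ for $i<D$, and $H^i_c(\wX_K,\mathcal V'/\varpi)_\wm=0$ for $i>D$. In particular $H^D(\wX_K,\mathcal V')_\wm$ is torsion free and surjects onto $H^D(\partial\wX_K,\mathcal V')_\wm$.
\item $H^*(\partial\wX_K,\mathcal V')_\wm=H^*(\wX_K^P,\mathcal V')_\wm$. This is zero if $\rb|_{\Gamma_L}$ is not modular.
\item $H^D(\wX_K,\mathcal V')_\wm[1/p]$ is cuspidal, and is a semisimple Hecke module. Each $\pi$ contributing to it has as base change a cusp form of unitary type $\Pi$, and $r_\pi=r(\Pi)$ is irreducible.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is the theorem of Caraiani and Scholze (\cite[Theorem 1.1]{cs}, \cite[Theorem 4.3.3]{acc}). It applies because $\rr$ has length two and satisfies (P1), $L\supset F_0$, and $L^+\neq\Q$.

For (2), the proof of \cite[Theorem 2.4.2]{acc} shows that the Galois representation of an eigenclass on any other stratum has at least three constituents. On $\wX_K^P$ it has the form $\sigma\oplus\sigma^{c,\vee}(1-2n)$ with $\sigma$ modular.

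The first statement of (3) is \cite[Theorem 2.4.11]{acc} and its proof, since the weight is CTG. By \cite{shin}, $\pi$ has a base change $\Pi$, compatible with $\pi$ above the unramified primes and the primes split in $F_0$, which is an isobaric sum of conjugate self dual discrete representations. If $\Pi$ were not cuspidal, $\rb^c$ would be a twist of $\rb^\vee$ over $L$, contrary to (i). If $r_\pi$ were reducible, it would be $\sigma\oplus\sigma^{c,\vee}(1-2n)$ with $\det\sigma$ pure of weight $n(2n-1)$. At each embedding the Hodge--Tate weights of the two summands would then have the same sum, which is impossible.
\end{proof}

\subsection{Ordinary parts}
For $v|p$ let $U_v$ be the Hecke operator of $z_v=\diag(p1_n,1_n)$, divided by the smallest power of $p$ occurring as an eigenvalue of $z_v$ on $\mathcal V$. The following is standard; compare \cite[\S3.1]{cn} and \cite{hev}.

\begin{lemma}\label{ord}
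Let $\pi$ be as in Theorem \ref{known}. If $U_v$ has a unit eigenvalue $u$ on $\pi_v^{K_v(b)}$, then $r_\pi|_{\Gamma_w}$ has a subrepresentation $r_1$ with Hodge--Tate weights $h_1,\dots,h_n$, and $u=\pm\det r_1(\Art p)$. Conversely, if there is such an $r_1$, then $U_v$ has a unit eigenvalue as soon as $b$ is large in terms of the inertial type of $\pi_v$.
\end{lemma}

\begin{proof}
By Casselman's theorem, the non-zero eigenvalues of $U_v$ are given by the action of $z_v$ on the $(K_v(b)\cap M)$-invariants of the Jacquet module. By local-global compatibility they have the form $\pm p^{-h}\det W_1(\Art p)$, where $h=[L_w:\Q_p](h_1+\dots+h_n)$ and $W_1$ is an $n$-dimensional summand of the semisimplified Weil--Deligne representation. If one of them is a unit, the Newton and Hodge polygons meet at abscissa $n$. The slopes to the left are then at most $h_n$, and those to the right are at least $h_{n+1}$. The part of slope at most $h_n$ is weakly admissible and gives $r_1$.

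Conversely, $r_1$ gives the same separation of slopes. Since $h_{n+1}-h_n>1$, the monodromy operator preserves the two parts. So $\pi_v$ is irreducibly induced from $P$, and the required exponent occurs in its Jacquet module.
\end{proof}

We say that a lifting of $\rr|_{\Gamma_L}$ of our weight is {\em $\Sigma$-ordinary} if for every $v|p$ it has such a subrepresentation $r_1$, whose reduction has the same constituents as $\rb|_{\Gamma_w}$ if $v$ lies above $\Sigma$, and as $\rb'|_{\Gamma_w}$ otherwise. By conjugate self duality there is then a subrepresentation of the same residual type at $w^c$. No ordinarity condition is imposed on the two blocks themselves.

Let $\zeta_w=\theta(\Art_{L_w}p)$, which has order $t$. If the constituents of $\overline r_1$ coming from $\rb$ have total dimension $i$, the $t$-primary part of $\overline u\in\overline\F_p^\times$ is $\zeta_w^{2i-n}$. Hence the direct summand
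\[ H^*(\wX_K,\mathcal V')_\wm^\Sigma \]
on which each $U_v$ is invertible, with residual eigenvalues of $t$-primary part $\zeta_w^n$ above $\Sigma$ and $\zeta_w^{-n}$ elsewhere, involves in degree $D$ only $\Sigma$-ordinary representations.

\subsection{Descent with bounded level}

\begin{prop}\label{descent}
Fix a finite set of inertial types at the places of $F'$ above $S$. There is a compact open subgroup $K_S\subset\prod_{v|S}\widetilde G(F'^+_v)$ with the following property. Let $\Pi$ be a cusp form of unitary type over $F'$, of our weight and with these types, which is unramified at the non-split places outside $S$. Then $\Pi$ is the base change of a cuspidal representation $\pi$ of $\widetilde G$ such that $\pi_\infty$ is a discrete series, $\pi_v\cong\Pi_w$ at split places, $\pi_v$ is spherical at the non-split places outside $S$, and $\pi_S^{K_S}\neq0$.
\end{prop}

\begin{proof}
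Take for $\pi$ the globally generic descent of \cite{grs}. It exists for the stable base change, because the regular archimedean parameter determines which Asai $L$-function has a pole. By \cite{kk}, $\Pi$ is a strong base change of $\pi$. This gives the assertions at archimedean and split places.

At a non-split place, a generic representation is determined by its local base change (\cite{mor}). Outside $S$, the spherical representation with base change $\Pi_w$ is generic by the Casselman--Shalika formula, so it is $\pi_v$. Above $S$, the cuspidal support of $\pi_v$ consists of supercuspidal representations of linear groups occurring in the support of $\Pi_w$, and of a generic supercuspidal representation of a smaller unitary group. The base change of the latter is a sum of conjugate self dual supercuspidal representations occurring in the support of $\Pi_w$, and an inertial class contains only finitely many of these. So $\pi_v$ lies in one of finitely many Bernstein components.
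\end{proof}

\subsection{From torsion classes to cusp forms}
Now take $L=F$. Let $U\subset\GL_n(\A_F^\infty)$ be a neat principal congruence subgroup at which $\rb$ occurs. We take its level to be an integer supported on $S$ and exactly divisible by $p^b$, with $b\geq1$. Let $\m$ be the maximal ideal of $\rb$.

\begin{lemma}\label{degrees}
There is an integer $i_0\geq0$ with the following property. Let $\mathcal W\neq0$ be a finite free $\Or$-module with a continuous action of $U_p$ which is trivial modulo $\varpi$, and on which the centre acts by a character. Then $H^i(X_U,\mathcal W)_\m\neq0$ for $i_0<i<i_0+d$.
\end{lemma}

\begin{proof}
Let $Z=F^\times\cap U\cong\Z^{d-1}$, and let $\omega$ be the character by which it acts on $\mathcal W$. Let $\Lambda$ run over the fundamental groups of the components of $X_U$. Each contains $Z$, as do the groups defining the Hecke correspondences. So there is a Hecke equivariant spectral sequence
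\[ E_2^{i,j}=\bigoplus_\Lambda H^i(\Lambda/Z,H^j(Z,\mathcal W))\Longrightarrow H^{i+j}(X_U,\mathcal W). \]
Since $\det\Lambda\subset Z$, the subgroup $(\Lambda\cap\SL_n(F))\times Z$ has index dividing $n^{d-1}$ in $\Lambda$. Restriction to it is injective on $E_2$. For this product the sequence degenerates, because $R\Gamma(Z,\omega)$ is a direct sum of shifts of its cohomology groups. Hence our sequence degenerates at $E_2$.

Let $i_0$ be the largest $i$ with $(\bigoplus_\Lambda H^i(\Lambda/Z,k))_\m\neq0$. The Koszul complex shows that $H^j(Z,\mathcal W)$ is a non-zero sum of quotients of $\mathcal W$ for $0<j<d$. In degree $i_0$ the localized cohomology is right exact on such modules, so $(E_2^{i_0,j})_\m\neq0$.
\end{proof}

\begin{prop}\label{eis}
There is a set $\Sigma$ of $p$-adic places of $F^+$ with the following property. Let $R$ be a finite set of auxiliary places of $F^+$, and let $\chi:\Gamma_{F^+}\to1+xA_{p^N}$ be unramified outside $R$. Then there are cusp forms of unitary type $\Pi_1,\dots,\Pi_m$ over $F$, of our weight, such that:
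\begin{enumerate}[(1)]
\item each $r(\Pi_i)$ is a $\Sigma$-ordinary lifting of $\rr$, unramified outside $S$ and $R$;
\item inertia above $R$ acts with order dividing $p^N$, and the inertial types above $S$ lie in a finite set independent of $N$, $R$ and $\chi$;
\item the $\Or$-subalgebra of $\overline\Q_p^{\,m}$ generated by the traces of $(r(\Pi_i))_i$ has a homomorphism to $A_{p^N}$ taking this trace to the trace of $\rb\chi\oplus\rb'\chi^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
The $d-1$ consecutive degrees of Lemma \ref{degrees} lie between $0$ and $\dim X_U=D-1$. By (iii) there is a set $J$ of $p$-adic places of $F^+$ such that
\[ i_1=n^2\sum_{v\in J}[F_v^+:\Q_p] \]
is one of them.

Let $K$ be $K_v(b)$ above $p$, the Siegel parahoric at $R$, and elsewhere the principal congruence subgroup of the same level as $U$. Let $\Lambda_\chi$ be the group ring over $\Or$ of the image of $\chi$. We regard $\chi\circ\Art\circ\det$ as a character $\widetilde\chi$ of $M(\A_{F^+}^\infty)$ with values in $\Lambda_\chi^\times$. It is tame at $R$, so it defines a character of the Siegel parahorics there. Let $\mathcal V'=\mathcal V\otimes\Lambda_\chi$, with this action at $R$.

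The stratum $\wX_K^P$ is a disjoint union indexed by $P(\A_{F^+}^\infty)\backslash\widetilde G(\A_{F^+}^\infty)/K$. Consider the piece $X^J$ whose index is the block antidiagonal Weyl element $w_0$ at $v\in J$, and $1$ elsewhere. Its cohomology is a subquotient of that of $\wX_K^P$ for the spherical operators and the $U_v$. Indeed, in a representation induced from $P$, the functions supported on $Pw_0K_v(b)=Pw_0N(\Or_{F_v^+})$ are preserved by $U_v$, and evaluation at $1$ is compatible with $U_v$.

The space $X^J$ is a torus bundle over $X_U$. The cohomology of the fibre is the exterior algebra on a sum of modules indexed by $v|p$, of ranks $n_v=n^2[F_v^+:\Q_p]$. The operator $U_v$ covers the translation of $X_U$ by a central element of $M(F_v^+)$. For $v\in J$ this element is $w_0z_vw_0^{-1}$, and the map on the fibre is a restriction, which is $p^j$ times an isomorphism in degree $j$ at $v$. For $v\notin J$ the element is $z_v$, and the map is a corestriction, which is $p^{n_v-j}$ times an isomorphism. Filter $\mathcal V$ by the eigenvalues of the $z_v$. Each normalized $z_v$ acts as the identity on one graded piece, and on every other piece one of them is divisible by $p$. The Leray spectral sequence therefore shows that the part of $H^D(X^J,\mathcal V')$ on which all the $U_v$ are invertible is
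\[ H^{D-\sum_{v\notin J}n_v}(X_U,\mathcal W\otimes\Lambda_\chi)=H^{i_1}(X_U,\mathcal W\otimes\Lambda_\chi). \]
Here $\mathcal W$ is a lattice in an irreducible algebraic representation of $M$, and it satisfies the hypotheses of Lemma \ref{degrees}. The spherical operators act through the Satake transform.

The character $\widetilde\chi$ is trivial on $\GL_n(F)$. Multiplication by it identifies the last group with $H^{i_1}(X_U,\mathcal W)\otimes\Lambda_\chi$, and twists the Hecke action by $\chi^{\pm1}$. We normalize the action at $R$ so that the sign is $+$. By Lemma \ref{degrees}, this module has a subquotient which is free of rank one over $A_{p^N}$ and has the eigenvalues of $\rb\chi\oplus\rb'\chi^{-1}$.

The residual eigenvalue of $U_v$ on it is a value of the central character of $\m$, which corresponds to $\det\rb$ up to a power of $\overline\epsilon$. So its $t$-primary part is $\zeta_w^{\pm n}$, with a sign that depends only on $v$ and $J$. These signs define $\Sigma$.

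By Theorem \ref{known}, $A_{p^N}$ is a subquotient of the torsion free module $H^D(\wX_K,\mathcal V')_\wm^\Sigma$. Let the $\Pi_i$ be the base changes of the representations contributing to it. Then (1) and (3) hold. Part (2) follows from the level at $p$ and $R$. At the other places above $S$, the liftings of a fixed residual representation have only finitely many inertial types.
\end{proof}

\section{Non-vanishing of the boundary cohomology}

In this section we add the following hypothesis on $F'/F$.
\begin{enumerate}
\item[(BC)] If $\Pi$ is a cusp form of unitary type over $F$ and $r(\Pi)|_{\Gamma_{F'}}$ is irreducible, then this restriction is $r(\Pi')$ for a cusp form of unitary type $\Pi'$ over $F'$.
\end{enumerate}

\begin{thm}\label{main}
Assume (i), (ii), (iii) and (BC). Then $\rb|_{\Gamma_{F'}}$ is modular.
\end{thm}

The proof occupies the rest of the section. {\em We suppose that $\rb|_{\Gamma_{F'}}$ is not modular}, and work with $L=F'$.

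\subsection{Hecke algebras}
Take $\Sigma$ from Proposition \ref{eis}, then $R_N$ and $\chi_N$ from Proposition \ref{selmer}, and then $Q_N$ from Proposition \ref{tw}. Apply Proposition \ref{eis} to $(R_N,\chi_N)$. The resulting Galois representations remain irreducible on $\Gamma_E$ by Lemma \ref{mono}(1), so (BC) applies to them. Their restrictions to $\Gamma_{F'}$ are $\Sigma$-ordinary. By Proposition \ref{descent} and Lemma \ref{ord}, we can fix a neat level above $S$, independent of $N$, at which their descents to $\widetilde G$ all have vectors with unit $U_v$-eigenvalues.

Choose a place $w$ above each $v\in Q_N$, and an ordering of the eigenvalues of $\rr(\Frob_w)$. Put
\[ \Delta_N=\prod_{v\in Q_N}(k_w^\times\otimes\Z/p^N\Z)^{2n}\cong(\Z/p^N\Z)^{2nq}. \]
Let $K_N$ have at $Q_N$ the kernel of the map from the product of the Iwahori subgroups onto $\Delta_N$. Every lifting of $\rr|_{\Gamma_w}$ is a sum of characters $\psi_{w,1},\dots,\psi_{w,2n}$ lifting the ordered eigenvalues. As usual, the operators of the diagonal torus at $Q_N$ cut out a direct summand
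\[ M_N\subset H^D(\wX_{K_N},\mathcal V)_\wm^\Sigma \]
corresponding to these orderings. For each contributing $\pi$ it selects one line in $\pi_v$, on which the diagonal torus of the Iwahori subgroup acts through the $\psi_{w,i}\circ\Art$. Let $\T_N\subset\End(M_N)$ be the spherical Hecke algebra. It is local, reduced, and finite flat over $\Or$. By Hensel's lemma the $\psi_{w,i}$ take values in it, so $\Or[\Delta_N]$ acts through $\T_N$.

\begin{lemma}\label{free}
\begin{enumerate}[(1)]
\item $M_N$ is free over $\Or[\Delta_N]$, of rank $h$ independent of $N$.
\item There is a homomorphism $f_N:\T_N\to A_{p^N}$ giving the eigenvalues of $(\rb\chi_N\oplus\rb'\chi_N^{-1})|_{\Gamma_{F'}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By our assumption and Theorem \ref{known}, the localized cohomology agrees with the compactly supported cohomology, and modulo $\varpi$ it is concentrated in degree $D$. The cohomology at level $K_N$ is computed by a perfect complex over $\Or[\Delta_N]$, whose derived reduction to $k$ is the cohomology at Iwahori level. So $M_N$ is free. A contributing $\pi$ on which $\Delta_N$ acts trivially is unramified at $Q_N$, so the rank is that of $H^D(\wX_K,\mathcal V)_\wm^\Sigma$ at the level $K$ without auxiliary places.

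By the choice of level, the restrictions of all the $r(\Pi_i)$ of Proposition \ref{eis} define points of $\T_N$. This gives (2).
\end{proof}

Number $(nd')^2+1$ isolated places of $Q_N$. At the $l$-th one, choose a generator $\gamma$ of tame inertia, and let $\delta_l\in\Delta_N$ be the element corresponding to $\psi_{w,1}(\gamma)/\psi_{w,2}(\gamma)$. Let $\tau$ run over representatives of $\Gamma_{F_0}/\Gamma_{F'}$, of which there are $d'$. For a representation $\sigma$ of $\Gamma_{F'}$, define representations of $\Gamma_E$ by
\[ \sigma^\tau(g)=\sigma(\tau^{-1}g\tau),\qquad V(\sigma)=\bigotimes_\tau\bigwedge\nolimits^n\sigma^\tau. \]
The prime below an isolated place splits completely in $E$, and the level is hyperspecial at the other places above it. Hence:
\begin{enumerate}
\item[($*$)] For each $\tau$ and $l$ there is an inertia element of $\Gamma_E$ which, at every point $\pi$ of $\T_N$, has two eigenvalues on $r_\pi^\tau$ with ratio $\delta_l(\pi)$, and acts trivially on $r_\pi^{\tau'}$ for $\tau'\neq\tau$.
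\end{enumerate}

\begin{lemma}\label{galois}
There is a $\T_N$-linear action of $\Gamma_E^\der$ on $M_N$. If $\delta_l(\pi)\neq1$ for some $l$, the $\pi$-eigenspace of $M_N\otimes\overline\Q_p$ is a direct sum of copies of $V(r_\pi)$.
\end{lemma}

\begin{proof}
The space $\wX_{K_N}$ is a union of geometric components of a Shimura variety for the unitary similitude group (\cite[\S2.1]{cs}). The Galois action on the set of components is abelian. This gives the action of $\Gamma_E^\der$, which commutes with all the Hecke operators of $\widetilde G$.

In the localized cohomology of the whole Shimura variety, decompose the $\pi$-eigenspace under the centre of the similitude group, and let $H$ be a summand. We use the congruence relation: at a prime of hyperspecial level which splits completely in $E$, Frobenius satisfies the Hecke polynomial on compactly supported cohomology (\cite{wed}, \cite{wu}). The relation for constant coefficients at all levels above $p$ implies the relation for $\mathcal V$, since the localized cohomology lies in a single degree. The signature is $(n,n)$ at every real place. So on $H$ the Hecke polynomial is the characteristic polynomial of Frobenius on $V(r_\pi)\otimes\psi$, for a character $\psi$ of $\Gamma_E$. By the Chebotarev density theorem the relation holds for every $g\in\Gamma_E$.

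Lemma \ref{mono}(2) applies to $r_\pi$ and $\Gamma_E$. Indeed, the Hodge--Tate weights are distinct, and $\mathbf N$ lifts by the Schur--Zassenhaus theorem. So the closure of each $r_\pi^\tau(\Gamma_E)$ contains $\SL_{2n}$. By ($*$), the joint closure contains a non-scalar element of each factor. Taking conjugates, we see that it contains $\SL_{2n}^{d'}$. Now apply Lemma \ref{congr}.
\end{proof}

\subsection{The reducible locus}
We use \cite[\S\S1.4--1.5]{bc}. The image of $\T_N[\Gamma_{F'}]$ under the representations $r_\pi$ is a generalized matrix algebra
\[ \mathcal E_N=\begin{pmatrix}M_n(\T_N)&M_n(B_N)\\M_n(C_N)&M_n(\T_N)\end{pmatrix}, \]
where $B_N$ and $C_N$ are finite $\T_N$-submodules of $\T_N[1/p]$. The ideal $I_N=B_NC_N$ is the smallest one modulo which the trace is a sum of traces of deformations of $\rb$ and $\rb'$. In particular $f_N(I_N)=0$. The two deformations $\rho_N$ and $\rho_N'$ to $\T_N/I_N$ are unique, so $\rho_N'\cong\rho_N^{c,\vee}(1-2n)$. The upper right block gives an injection
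\begin{equation}\label{ext}
\Hom_{\T_N}(B_N,A_m)\hookrightarrow H^1(F',\Hom(\rb',\rb)\otimes A_m(\chi_N^2))
\end{equation}
for $m\leq p^N$, and the corresponding extensions are $\mathcal E_N$-modules. The same holds for $C_N$, with the blocks interchanged.

Let $w|p$. By (P2), $\rb|_{\Gamma_w}$ and $\rb'|_{\Gamma_w}$ have no common constituent. So the image of $\T_N[\Gamma_w]$ contains an idempotent $e_w$ lifting the projection onto $\rb$, and $e_w$ is conjugate in $\mathcal E_N$ to the standard idempotent. At each point $\pi$, the subrepresentation given by $\Sigma$-ordinarity is the image of $e_w$ if $w$ lies above $\Sigma$, and of $1-e_w$ otherwise. As $\T_N$ is reduced and flat, for $g\in\Gamma_w$ we get
\begin{equation}\label{triang}
(1-e_w)ge_w=0\ \text{ above }\Sigma,\qquad e_wg(1-e_w)=0\ \text{ above }\Sigma'.
\end{equation}

\begin{lemma}\label{bounds}
\begin{enumerate}[(1)]
\item For $m\leq p^N$ we have $\dim_kB_N\otimes_{\T_N}A_m\leq rm+C_0$ and $\dim_kC_N\otimes_{\T_N}A_m\leq sm+C_0$.
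\item There are an integer $j$ and a complete noetherian local ring $R_\infty$, both independent of $N$, such that $\dim R_\infty\leq j+2+2nq-nd'$ and $R_\infty$ surjects onto $(\T_N/I_N)[[Y_1,\dots,Y_j]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (\ref{triang}), the image of $1-e_w$ splits each extension in (\ref{ext}) at the places above $\Sigma'$. So (\ref{ext}) lands in $\Sel_\Sigma$, and we apply Proposition \ref{selmer}. The case of $C_N$ is symmetric.

(2) By (\ref{triang}), $g\mapsto e_wge_w$ is a representation $\Gamma_w\to\GL_n(\T_N)$. It reduces to $\rho_N|_{\Gamma_w}$ modulo $I_N$. At every point of $\T_N[1/p]$ it is potentially semistable, with fixed distinct Hodge--Tate weights and with type in a fixed finite set. So $\rho_N|_{\Gamma_w}$ factors through a quotient of the local lifting ring, independent of $N$, of dimension $1+n^2+[F'_w:\Q_p]n(n-1)/2$ (\cite[Theorem 3.3.4]{kis}). At the other places above $S$ the full lifting ring is flat of dimension $1+n^2$ (\cite[Theorem 2.5]{sho}). If $F'$ has $\nu$ places above $S$, the completed tensor product $R^{\rm loc}$ of these rings has dimension $1+n^2\nu+n(n-1)d'$.

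Consider the deformations of $\rb|_{\Gamma_{F'}}$ with these local conditions, framed above $S$, with no condition at the $2q$ places above $Q_N$, and unramified elsewhere. The dual Selmer group vanishes by Proposition \ref{tw}, and $H^0(F',\ad\rb(1))=0$. Each place above $Q_N$ contributes $n$ to the Euler characteristic, and each of the $d'$ complex places contributes $-n^2$. So the framed deformation ring is a quotient of a power series ring $R_\infty$ over $R^{\rm loc}$ in $2nq-n^2d'$ variables (\cite[\S6.2]{acc}). It is also a power series ring in $j=n^2\nu-1$ variables over the unframed ring. The latter surjects onto $\T_N/I_N$, which is generated by the traces of $\rho_N$.
\end{proof}

\subsection{Patching}
By Lemma \ref{bounds}, the numbers of generators of $B_N$, $C_N$, $I_N$ and the maximal ideal $\m_N$ of $\T_N$ are bounded independently of $N$. Fix a non-principal ultrafilter $\mathcal U$ on the positive integers. For $X=\T,M,B,C,\mathcal E$ put
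\[ X_\infty=\varprojlim_i\ \prod\nolimits_{\mathcal U}X_N/\m_N^iX_N. \]
Then $\T_\infty$ is a complete noetherian local ring and the other objects are finite modules over it. Moreover $\mathcal E_\infty$ is a generalized matrix algebra with off-diagonal modules $B_\infty$ and $C_\infty$. Let $I_\infty$ be the image of $B_\infty\otimes C_\infty\to\T_\infty$.

The abstract group $\boldsymbol\Gamma=\prod_N\Gamma_{F'}$ maps to $\mathcal E_\infty^\times$. Its image spans $\mathcal E_\infty$, because a bounded number of group elements span each $\mathcal E_N$. It contains the normal subgroups $\boldsymbol\Gamma_1=\prod_N\Gamma_E$ and $\boldsymbol\Gamma_2=\prod_N\Gamma_E^\der$, and $\boldsymbol\Gamma_2$ acts on $M_\infty$.

Let $S_\infty=\Or[[\Z_p^{2nq}]]$. Choose surjections $\Z_p^{2nq}\to\Delta_N$ under which the $\delta_l$ are the images of fixed members of a basis. By Lemma \ref{free} we have $\m_N^hM_N\subset\m_{S_\infty}M_N$, and it follows that $M_\infty$ is free of rank $h$ over $S_\infty$. The action of $S_\infty$ factors through $\T_\infty$. So $M_\infty$ is a Cohen--Macaulay $\T_\infty$-module of dimension $1+2nq$.

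Its support is all of $\Spec\T_\infty$. Indeed, if $y\in\T_N$ and $yM_N\subset\m_{S_\infty}^iM_N$, then $y^h\in\m_{S_\infty}^i\T_N$ by the Cayley--Hamilton theorem. So every element of the annihilator of $M_\infty$ is nilpotent.

The $f_N$ give a homomorphism $\T_\infty\to k[[x]]$ whose kernel $\mathfrak p$ contains $I_\infty$. Choose a prime $\q\subset\mathfrak p$ minimal over $I_\infty$, and put
\[ A=(\T_\infty)_\q,\qquad M=(M_\infty)_\q,\qquad c=\dim A=\operatorname{depth}M. \]
We have $c=1+2nq-\dim\T_\infty/\q$, which is also the height of the inverse image of $\q$ in $S_\infty$. By Lemma \ref{bounds}(2),
\begin{equation}\label{codim}
c\geq nd'-1.
\end{equation}
By Lemma \ref{bounds}(1), $B_\infty\otimes k[[x]]$ has rank at most $r$. So $(B_\infty)_{\mathfrak p}$, and hence $(B_\infty)_\q$, is generated by $r$ elements. Likewise $(C_\infty)_\q$ is generated by $s$ elements. By Krull's height theorem, $c\leq rs$.

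If $r_0\leq0$, then $s_0>0$ and (\ref{rs}) gives $r=0$, contradicting (\ref{codim}). So $r_0>0$, and similarly $s_0>0$. Thus $r=er_0$ and $s=es_0$. Since $e\geq2$, we obtain
\begin{equation}\label{numerics}
r+s=nd',\qquad\max(r,s)\leq nd'-2<c\leq(nd')^2.
\end{equation}

One of the $\delta_l$, say $\delta$, has infinite order in the residue field of $\q$. Otherwise $\q$ would contain elements $\delta_l^{p^a}-1$ for all $l$. These form a regular sequence of length $(nd')^2+1$ in $S_\infty$, contrary to (\ref{numerics}). In particular $\delta-1$ is a unit of $A$, and $\delta$ has infinite order at every point of $\Spec A$.

\subsection{End of the proof}
Let $Y$ be the punctured spectrum of $A$. On $Y$ the ideal $I_\infty$ is the unit ideal. So $B_\infty$ defines an invertible sheaf $\mathcal L$, whose inverse is defined by $C_\infty$, and
\[ \mathcal E_\infty|_Y=\End(\mathcal R),\qquad\mathcal R=\mathcal L^{\oplus n}\oplus\Or_Y^{\oplus n}. \]
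Thus $\boldsymbol\Gamma$ acts on $\mathcal R$, absolutely irreducibly on each fibre. The vector bundle $V(\mathcal R)=\bigotimes_\tau\bigwedge^n\mathcal R^\tau$ has an action of $\boldsymbol\Gamma_1$. As a vector bundle,
\begin{equation}\label{twists}
V(\mathcal R)\cong\bigoplus_{j=0}^{nd'}(\mathcal L^j)^{\oplus m_j},\qquad\text{with all }m_j\geq1.
\end{equation}

\begin{lemma}\label{morita}
There is a coherent sheaf $\mathcal N$ on $Y$ with $M|_Y\cong V(\mathcal R)\otimes\mathcal N$.
\end{lemma}

\begin{proof}
Let $y\in Y$. We apply Lemma \ref{mono}(2) to the fibre $\mathcal R_y$ and to $\boldsymbol\Gamma_1$. The group $\mathbf N$ lifts to the image of $\Gamma_E$ in each $\mathcal E_N^\times$ by the Schur--Zassenhaus theorem, and so it lifts in the limit. The elements in ($*$) give an element of $\boldsymbol\Gamma_1$ with two eigenvalues of ratio $\delta$, so the image is infinite modulo scalars. Using ($*$) as in Lemma \ref{galois}, we find that the joint closure of the images of $\boldsymbol\Gamma_1$ on the $\mathcal R_y^\tau$ contains $\SL_{2n}^{d'}$. The same then holds for $\boldsymbol\Gamma_2$. Hence $\boldsymbol\Gamma_2$ acts absolutely irreducibly on $V(\mathcal R)_y$.

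Choose $g_1,\dots,g_m\in\boldsymbol\Gamma_2$ whose images form a basis of $\End(V(\mathcal R)_y)$. The trace of $V$ is a product of coefficients of characteristic polynomials, so it is defined over each $\T_N$ and over $\T_\infty$. Put $\mathfrak d=\det(\tr V(g_ig_j))$, which is a unit at $y$. For $g\in\boldsymbol\Gamma_2$, Cramer's rule gives universal polynomials $a_i(g)$ in these traces and the $\tr V(gg_j)$ such that
\[ \mathfrak d\,V(g)=\sum_ia_i(g)V(g_i) \]
wherever $\mathfrak d$ is invertible. We claim that
\[ (\delta-1)\,\mathfrak d\,\Bigl(\mathfrak d\,g-\sum_ia_i(g)g_i\Bigr) \]
annihilates $M_\infty$. It is enough to check the corresponding statement on each eigenspace of each $M_N\otimes\overline\Q_p$. There either $(\delta-1)\mathfrak d$ vanishes, or the statement follows from Lemma \ref{galois}.

Near $y$, the linear map $\End(V(\mathcal R))\to\End(M|_Y)$ taking $V(g_i)$ to $g_i$ therefore takes $V(g)$ to $g$ for every $g\in\boldsymbol\Gamma_2$. So it is an algebra homomorphism, and it does not depend on the $g_i$. These maps glue, making $M|_Y$ a module over $\End(V(\mathcal R))$. The lemma follows by Morita equivalence.
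\end{proof}

Since $c\geq2$, we have $H^0(Y,M|_Y)=M$. By Lemma \ref{morita} and (\ref{twists}), the module $H^0(Y,\mathcal N\otimes\mathcal L^j)$ is a direct summand of $M$ for $0\leq j\leq nd'$. It is therefore finitely generated and has no local cohomology in degrees less than $c$. The sheaves $\mathcal L$ and $\mathcal L^{-1}$ are generated by $r$ and $s$ sections, whose products lie in $I_\infty A\subset\q A$. By (\ref{numerics}), Lemma \ref{window} applies and gives $\mathcal N=0$. Then $M=0$, which is impossible because $M_\infty$ has full support. This proves Theorem \ref{main}.\qed

\section{Base change theorems}

\begin{proof}[Proof of the theorem in the introduction]
If $F'/F$ is Galois and solvable, then (BC) holds by \cite{ac}; see \cite[Lemma 2.2.2]{blggt}. The twist made in \S\ref{setup} does not affect modularity over $F$ or $F'$. So the result follows from Theorem \ref{main}.
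\end{proof}

For the corollary we need base change in degree $p$. This is an instance of the method of \cite{tv}, and we recall the argument.

\begin{prop}\label{smith}
Let $F_1/F$ be a cyclic extension of degree $p$ of CM fields containing an imaginary quadratic field. If $\rb$ is modular over $F$, then the semisimplification of $\rb|_{\Gamma_{F_1}}$ is modular.
\end{prop}

\begin{proof}
Let $\sigma$ generate the Galois group. Let $U$ and $U_1$ be neat principal congruence subgroups over $F$ and $F_1$ of the same level, with $\rb$ occurring at level $U$. By neatness and Hilbert's Theorem 90, $X_U$ is a union of components of the fixed locus $X_{U_1}^\sigma$. By Smith's theorem, the cohomology of this locus is the Tate cohomology of $\sigma$ on the mod $p$ cochains of $X_{U_1}$. If $v$ is a good place which splits in $F_1$, the operator $\prod_{w|v}T_w^{(j)}$ acts on it as $T_v^{(j)}$, preserving the summand $H^*(X_U,\overline\F_p)$ (\cite[\S\S4--5]{tv}).

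So the eigenvalues $t_v^{(j)}$ of $\rb$ occur for these operators in the Tate cohomology of some $H^i(X_{U_1},\overline\F_p)$. Systems of eigenvalues which are not fixed by $\sigma$ contribute nothing to it. Hence there is a $\sigma$-invariant system $(t_w^{(j)})$ with $(t_w^{(j)})^p=t_v^{(j)}$ at the split places. By the Chebotarev density theorem, the Frobenius twist of its Galois representation is the semisimplification of $\rb|_{\Gamma_{F_1}}$.
\end{proof}

\begin{proof}[Proof of the corollary]
The field $L$ is totally real, and $FL/F$ is a tower of cyclic extensions of degree $p$. By (i) and Proposition \ref{smith}, $\rb$ is modular over $FL$. The local degrees of $F^+L$ at $p$ are at most $[F^+:\Q]$, and its degree exceeds $n^2[F^+:\Q]$. So (iii) holds for $FL$, and the theorem applies to $F'/FL$.
\end{proof}

\end{document}
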